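\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lf}{\operatorname{LF}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\gt}{\operatorname{GT}}
\newcommand{\lin}{\operatorname{span}}

\begin{document}

\title{Cotype and Grothendieck's theorem for Lipschitz free spaces
on graphs of bounded treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two theorems.

(1) The Lipschitz free space on a graph of treewidth $t$, with
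arbitrary edge lengths, has cotype $2$ and satisfies Grothendieck's
theorem, both with constant $O(t^{9/2})$. This applies to every
recursive family of graphs and to every minor-closed family which
omits a planar graph. In particular, the earth mover distance over
such a family is not universal.

(2) The same estimates hold for every finite-dimensional space whose
unit ball is the absolutely convex hull of a system of vectors of
branch-width $t$. Consequently, the quotient of $L_1$ by the closed
span of any subsequence of the Haar system satisfies Grothendieck's
theorem.

Both results come from a truncation theorem for random Lipschitz
functions. Its proof uses (a) a maximal inequality from the theory of
matrix weights and (b) a change of density, found as a fixed point,
which makes all the relevant harmonic extension operators uniformly
bounded.
\end{abstract}

\tableofcontents

\section{Introduction}

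\subsection{Definitions and notation}\label{S:Def}

All spaces are real. Let $M$ be a metric space with a base point, and
let $\lip_0(M)$ be the space of Lipschitz functions vanishing at this
point, normed by the Lipschitz constant. A \emph{molecule} is a
finitely supported function on $M$ with sum zero. Molecules act on
$\lip_0(M)$ by summation, and their closure in $\lip_0(M)^*$ is the
\emph{Lipschitz free space} $\lf(M)$. One has $\lf(M)^*=\lip_0(M)$,
and $\lf(N)$ is isometrically a subspace of $\lf(M)$ whenever
$N\subset M$. If $\mu$ and $\nu$ are probability measures on a finite
space $M$, then $\|\mu-\nu\|_{\lf(M)}$ is their earth mover
(Wasserstein-$1$) distance. See \cite[Chapter 10]{Ost13} for these
facts.

A \emph{weighted graph} is a finite connected graph $G=(V,E)$ with
edge lengths $\ell(e)>0$. We give $V$ the shortest path metric and
write $\lf(G)$ for its free space. For an edge $e=pq$, oriented
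arbitrarily, put
\begin{equation}\label{E:xe}
x_e=\frac{\1_p-\1_q}{\ell(e)}.
\end{equation}
Then $\lip(f)=\max_e|f(x_e)|$, so the unit ball of $\lf(G)$ is the
convex hull of the vectors $\pm x_e$.

Throughout, $\ep_1,\ep_2,\dots$ are independent uniform random signs.
The \emph{cotype $2$ constant} $C_2(X)$ of a Banach space $X$ is the
least $C$ such that
\[
\Big(\sum_i\|y_i\|^2\Big)^{1/2}\le
C\Big(\E\Big\|\sum_i\ep_iy_i\Big\|^2\Big)^{1/2}
\]
for all finite sequences $(y_i)$ in $X$. The \emph{$p$-summing norm}
$\pi_p(T)$ of an operator $T$ defined on $X$ is the least $C$ such that
\[
\sum_i\|Ty_i\|^p\le C^p\sup_{\|f\|_{X^*}\le1}\sum_i|f(y_i)|^p
\]
for all such sequences. We denote by $\gt(X)$ the least $C$ such that
$\pi_1(u)\le C\|u\|$ for every operator $u:X\to\ell_2$. The space $X$
\emph{satisfies Grothendieck's theorem} if $\gt(X)<\infty$. Our
reference for this theory is \cite{Pis86}.

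\subsection{Historical remarks}

Cotype $2$ and Grothendieck's theorem are two of the principal local
properties of $L_1$. Few natural spaces which are far from $L_1$ are
known to have both. The classical examples are the quotients of $L_1$
by reflexive subspaces, due to Kislyakov and Pisier (see
\cite[Chapter 6]{Pis86}), and $L_1/H^1$, due to Bourgain \cite{Bou84}.

For free spaces, the question of cotype was raised by Bourgain
\cite{Bou86}. He showed that the free spaces on Hamming cubes contain
the spaces $\ell_\infty^k$ uniformly, and asked about the plane. Finite
cotype of the free space is equivalent to the statement that the earth
mover distance is not \emph{universal}, that is, it does not contain
all finite metric spaces with uniformly bounded distortion; see the
discussion in \cite{ANN18}.

The obvious way to prove that a free space has cotype $2$ is to embed
it into $L_1$. This works for trees, but fails for planar grids
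\cite{NS07}, and it fails already for graphs of treewidth $2$.
Dilworth, Kutzarova, and Ostrovskii \cite{DKO20} proved that the free
spaces on the diamond graphs $D_n$, on the Laakso graphs, and on many
other recursive families are far from $\ell_1^N$. They asked whether
the spaces $\lf(D_n)$ embed uniformly into $\ell_1$, and whether they
contain $\ell_\infty^k$ uniformly. The first question was answered
negatively by Baudier, Gartland, and Schlumprecht \cite{BGS23}.
Gartland and Ostrovskii \cite{GO26} then showed that, for diamond and
Laakso graphs, the $L_1$-distortion of the free space has the largest
possible order.

As for the second question, Ostrovska and Ostrovskii \cite{OO21}
excluded \emph{isometric} copies of $\ell_\infty^k$, for large $k$, in
the free spaces on a class of recursive families. Recently Dilworth,
Kutzarova, Ostrovskii, and Speckhofer \cite{DKOS26} answered the
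question by proving that quotients of $L_1$ by subsequences of the Haar
system have cotype $2$. This is the result closest to ours. It applies
to diamonds because their cycle spaces are spanned by Haar functions
\cite[Section 6]{DKO20}. We need no such description, no
self-similarity, and no restriction on the edge lengths. As far as we
know, Grothendieck's theorem is new even for $\lf(D_n)$.

\subsection{Overview of the results}

The two notions of width used below are recalled in Section
\ref{S:Width}. For an integer $t\ge1$ we put
\[
\Lambda_t=96\,t^{9/2}.
\]

\begin{enumerate}

\item[{\bf 1.}] Our main result on free spaces is the following.

\begin{theorem}\label{T:Graph}
If $G$ is a weighted graph of treewidth at most $t$, then
\[
C_2(\lf(G))\le8\Lambda_t\qquad\hbox{and}\qquad
\gt(\lf(G))\le32\Lambda_t.
\]
\end{theorem}

By Bourgain's example, the constants must depend on $t$. Planar grids
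have unbounded treewidth, so the theorem does not answer his question
about the plane.

\item[{\bf 2.}] Only the linear dependencies among the vectors
\eqref{E:xe} matter in the proof, and we obtain a theorem about
general normed spaces.

\begin{theorem}\label{T:General}
Let the unit ball of a finite-dimensional normed space $X$ be the
convex hull of $\{\pm x_e:e\in E\}$, where the system $(x_e)_{e\in E}$
has branch-width at most $t$. Then:
\begin{enumerate}
\item[{\rm(i)}] $C_2(X)\le8\Lambda_t$;
\item[{\rm(ii)}] every operator $T$ from $X^*$ into a Banach space $F$
of cotype $2$ satisfies $\pi_2(T)\le8\,C_2(F)^3\Lambda_t\|T\|$;
\item[{\rm(iii)}] $\gt(X)\le32\Lambda_t$.
\end{enumerate}
\end{theorem}

Some power of $t$ is necessary here, since $X=\ell_\infty^t$ satisfies
the hypothesis.

\item[{\bf 3.}] Theorem \ref{T:General} is deduced in Section
\ref{S:Main} from a truncation theorem, which is proved in Section
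\ref{S:Proof}. Section \ref{S:Cons} contains consequences for
recursive and minor-closed families of graphs, for fractals, and for
martingale subspaces of $L_1$, as well as a Grothendieck inequality
for Lipschitz functions.

\end{enumerate}

Several ingredients come from earlier work. Deducing Grothendieck-type
theorems from the truncation of random sums is a classical method.
Combining truncation with a change of density is the scheme of
Bourgain's work on $H^\infty$ \cite{Bou84}. Lemma \ref{L:Max} is a
version of the matrix-weighted maximal inequality of Petermichl, Pott,
and Reguera \cite{PPR19}, and our proof of it follows the argument by
which Culiuc and Treil \cite{CT19} proved the matrix Carleson
embedding theorem. Our contribution is to recognize this structure in
any system of vectors of bounded branch-width, and to construct from it
the weight of Lemma \ref{L:Weight}, for which truncation can be done by
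omitting martingale differences.

\subsection{Treewidth and branch-width}\label{S:Width}

\begin{definition}
A graph $G$ has \emph{treewidth at most $t$} if there are a tree and
sets $V_a\subset V(G)$ of cardinality at most $t+1$, indexed by its
nodes and called \emph{bags}, such that both ends of each edge lie in a
common bag, and the nodes whose bags contain any given vertex form a
nonempty subtree.
\end{definition}

A \emph{decomposition} of a finite nonempty set $E$ is a family $\D$ of
its subsets obtained as follows. Start with $E$, split it into two
nonempty parts, called its \emph{children}, and continue splitting
until only singletons, the \emph{leaves}, remain. Any two members of
$\D$ are nested or disjoint.

\begin{definition}
Let $(x_e)_{e\in E}$ be a finite system of vectors. For $I\subset E$
put
\[
X_I=\lin\{x_e:e\in I\},\qquad B_I=X_I\cap X_{E\setminus I}.
\]
The system has \emph{branch-width at most $t$} if $E$ has a
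decomposition $\D$ such that $\dim B_I\le t$ for all $I\in\D$.
\end{definition}

Up to an additive constant depending on conventions, this is the
branch-width of the matroid represented by the vectors. The next lemma
is a standard observation, see \cite{RS91}. It shows that Theorem
\ref{T:Graph} is a special case of Theorem \ref{T:General}.

\begin{lemma}\label{L:Width}
If a weighted graph has treewidth at most $t$, then the system
\eqref{E:xe} has branch-width at most $t$.
\end{lemma}

\begin{proof}
Root the tree which indexes the bags, and assign each edge of the graph
to one node whose bag contains its ends. Let $E_a$ be the set of edges
assigned to $a$ or to its descendants. It is the disjoint union of the
following \emph{pieces} of $a$: the single edges assigned to $a$, and
the nonempty sets $E_b$, where $b$ is a child of $a$. Splitting off
the pieces one at a time, starting from the root, we get a
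decomposition in which every set $I$ is a union of pieces of one node
$a$.

Suppose that a vertex is incident to an edge in $I$ and to an edge
outside $I$. The path between the nodes to which these edges are
assigned contains $a$, so the vertex lies in $V_a$. Thus $B_I$ consists
of molecules supported in $V_a$, and $\dim B_I\le t$.
\end{proof}

\section{The truncation theorem and its use}\label{S:Main}

\begin{theorem}\label{T:Trunc}
Let $X$ and $(x_e)_{e\in E}$ be as in Theorem \ref{T:General}, and let
$\eta>0$. Suppose that $f_1,\dots,f_k\in X^*$ satisfy
\begin{equation}\label{E:Adm}
\sum_{i=1}^kf_i(x_e)^2\le1\qquad(e\in E).
\end{equation}
Then there are functions $g,r:\{-1,1\}^k\to X^*$ such that
$\sum_i\ep_if_i=g(\ep)+r(\ep)$ and
\[
\max_\ep\|g(\ep)\|_{X^*}\le\frac{\Lambda_t}{\eta^2},\qquad
\max_{e\in E}\E\,|r(\ep)(x_e)|^2\le\eta^2.
\]
\end{theorem}

For a graph, \eqref{E:Adm} says that $(f_1,\dots,f_k)$ is a
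$1$-Lipschitz map into $\ell_2^k$. The random function
$\sum_i\ep_if_i$ has a moderate slope on any given edge with high
probability, but its Lipschitz constant may be $\sqrt k$ for every
choice of signs. The theorem makes the Lipschitz constant bounded,
while changing the slope on each edge only slightly in mean square.

\begin{proof}[Proof of Theorem \ref{T:General}, assuming Theorem
\ref{T:Trunc}]
Call a sequence $(f_i)$ \emph{admissible} if it satisfies
\eqref{E:Adm}. By convexity, this is equivalent to
$\sum_if_i(x)^2\le\|x\|^2$ for all $x\in X$.

(i) Fix $y_1,\dots,y_k\in X$, not all zero, and let $\kappa$ be the
maximum of $\sum_if_i(y_i)$ over admissible sequences. Taking for $f_i$
a norming functional of $y_i$ multiplied by
$\|y_i\|/(\sum_j\|y_j\|^2)^{1/2}$, we see that
$\kappa\ge(\sum_i\|y_i\|^2)^{1/2}$.

Apply Theorem \ref{T:Trunc} with $\eta=1/2$ to a sequence $(f_i)$ at
which the maximum is attained, and put $r_i=\E[\ep_ir]$. By Bessel's
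inequality, $(2r_i)$ is admissible. Therefore
\[
\kappa=\E\,(g+r)\Big(\sum_i\ep_iy_i\Big)
=\E\,g\Big(\sum_i\ep_iy_i\Big)+\sum_ir_i(y_i)
\le4\Lambda_t\,\E\Big\|\sum_i\ep_iy_i\Big\|+\frac\kappa2,
\]
which proves (i).

(ii) Let $C=C_2(F)$, and apply Theorem \ref{T:Trunc} with
$\eta=1/(2C)$ to an admissible sequence. The definition of $\pi_2$
gives $(\E\|Tr\|^2)^{1/2}\le\eta\,\pi_2(T)$. Hence
\[
\Big(\sum_i\|Tf_i\|^2\Big)^{1/2}
\le C\big(\E\|Tg+Tr\|^2\big)^{1/2}
\le4C^3\Lambda_t\|T\|+\tfrac12\pi_2(T).
\]
The supremum of the left-hand side over admissible sequences is
$\pi_2(T)$, which is finite because $\dim X<\infty$. This proves (ii).

(iii) It suffices to consider an operator
$u=(f_1,\dots,f_k):X\to\ell_2^k$ of norm at most $1$, so that $(f_i)$
is admissible. Let $y_1,\dots,y_n\in X$ be such that the operator
$T:X^*\to\ell_1^n$, $Tf=(f(y_j))_j$, has norm at most $1$. We use
Khintchine's inequality with its optimal constant $\sqrt2$, which also
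gives $C_2(\ell_1^n)\le\sqrt2$. By (ii),
\[
\sum_j\|uy_j\|_2\le\sqrt2\;\E\Big\|T\sum_i\ep_if_i\Big\|_1
\le\sqrt2\,\pi_2(T)\le32\Lambda_t.\qedhere
\]
\end{proof}

\section{Proof of the truncation theorem}\label{S:Proof}

\subsection{A Euclidean reformulation}\label{S:Reform}

We begin with two reductions.

First, we may assume that the $f_i$ span $X^*$. Indeed, choose a basis
$(f'_j)$ of $X^*$ satisfying \eqref{E:Adm}, and let $0<\delta<1$. Apply
the theorem to the sequence consisting of all $\sqrt{1-\delta^2}f_i$
and all $\delta f'_j$, and average $g$ and $r$ over the additional
signs. This gives the conclusion for $(\sqrt{1-\delta^2}f_i)$. Now let
$\delta\to0$ and use compactness.

Second, let $\D$ be a decomposition with $\dim B_I\le t$ for all
$I\in\D$. We list every vector $x_e$ twice, and make its two copies the
children of the former leaf $\{e\}$. The spaces $B_I$ of the old sets
do not change, and for every new leaf we have
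\begin{equation}\label{E:Leaf}
X_{E\setminus\{e\}}=X,\qquad B_{\{e\}}=\lin\{x_e\}.
\end{equation}
From now on, $I,J,K$ denote members of this enlarged decomposition
$\D$.

We identify $X$ with a subspace of $\ell_2^k$ by the injective map
$x\mapsto(f_i(x))_i$, and write $\langle\cdot,\cdot\rangle$ and
$|\cdot|$ for the resulting inner product and norm. Then $|x_e|\le1$.
In this section, orthogonal complements, adjoints, and operator norms
refer to this Euclidean structure on $X$, unless stated otherwise. Let
$\Pi_I$ be the orthogonal projection of $X$ onto $B_I$.

Let $\xi$ be the orthogonal projection of $(\ep_1,\dots,\ep_k)$ onto
$X$, so that $\sum_i\ep_if_i(x)=\langle\xi,x\rangle$. For $a\in X$ we
have $\E\langle\xi,a\rangle^2=|a|^2$ and
$\E\langle\xi,a\rangle^4\le3|a|^4$. Consequently
\begin{equation}\label{E:Moments}
\E|\Pi_I\xi|^2\le t,\qquad \E\,q(\xi)^2\le3\big(\E\,q(\xi)\big)^2
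\end{equation}
for every nonnegative quadratic form $q$ on $X$. For the second
inequality, write $q$ as a sum of squares of linear forms and use the
triangle inequality in $L_2$.

By \eqref{E:Leaf}, $|\langle y,x_e\rangle|\le|\Pi_{\{e\}}y|$ for
$y\in X$. Thus it is enough to find, for each $\lambda>0$, a function
$g:\{-1,1\}^k\to X$ such that
\begin{equation}\label{E:Goal}
\max_\ep|\Pi_Ig(\ep)|\le\lambda,\qquad
\E|\Pi_I(\xi-g)|^2\le\frac{\Lambda_t}{\lambda}\qquad(I\in\D).
\end{equation}
Theorem \ref{T:Trunc} then follows by taking $\lambda=\Lambda_t/\eta^2$.

\subsection{Harmonic extensions}

A \emph{weight} is a family $w=(w_I)_{I\in\D}$ of positive numbers with
sum $1$. It defines a second inner product on $X$:
\[
\langle y,z\rangle_w=\sum_Jw_J\langle\Pi_Jy,\Pi_Jz\rangle,\qquad
\|y\|_w^2=\langle y,y\rangle_w.
\]
This form is positive definite by \eqref{E:Leaf}.

Put $Y_I=(X_{E\setminus I})^\perp$. These spaces increase with $I$. We
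have $Y_E=X$, and $Y_I=\{0\}$ if $I$ is a leaf. If $J$ contains $I$ or
is disjoint from $I$, then $B_J\subset X_{E\setminus I}$. Therefore
\begin{equation}\label{E:Local}
\Pi_JY_I=\{0\}\quad\hbox{unless}\quad J\subsetneq I.
\end{equation}
In particular, $Y_I$ and $Y_K$ are $w$-orthogonal if $I$ and $K$ are
disjoint.

Let $S_I$ be the $w$-orthogonal projection onto $Y_I$. If $I$ has
children $I'$ and $I''$, put $\Delta_I=S_I-S_{I'}-S_{I''}$. For a leaf
put $\Delta_I=0$. The $\Delta_I$ are $w$-orthogonal projections with
mutually $w$-orthogonal ranges, the range of $\Delta_I$ lies in $Y_I$,
and
\[
S_I=\sum_{K\subseteq I}\Delta_K,\qquad \sum_K\Delta_K=1.
\]
For $J\subseteq I$ we define
\begin{equation}\label{E:H}
H_{JI}=\Pi_J(1-S_I)=\Pi_J\sum_{K\supsetneq I}\Delta_K,
\end{equation}
where the second equality follows from \eqref{E:Local}.

In the case of a graph, one may think of $y\in X$ as a function on the
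vertices and of $\Pi_Iy$ as its values on the boundary of $I$. Then
$(1-S_I)y$ is obtained by replacing $y$ inside $I$ with the extension
of least energy, and $H_{JI}y$ is the restriction of this extension to
the boundary of $J$.

\begin{lemma}\label{L:H}
Let $J\subseteq K\subseteq I$ and $y,z\in X$. Then:
\begin{enumerate}
\item[{\rm(a)}] $H_{II}=\Pi_I$ and $H_{JI}=H_{JI}\Pi_I$;
\item[{\rm(b)}] $H_{JK}H_{KI}=H_{JI}$;
\item[{\rm(c)}] $\sum_{L\subseteq I}w_L
\langle\Pi_Ly-H_{LI}y,\,H_{LI}z\rangle=0$, where $L$ runs over $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\Pi_IS_I=0$ by \eqref{E:Local}, which gives the first
identity. For the second, let $\Pi_Iy=0$. Since
$B_I^\perp=Y_I+X_I^\perp$, we can write $y=y_1+y_2$ with $y_1\in Y_I$
and $y_2\in X_I^\perp$. Then $\Pi_Ly_2=0$ for all $L\subseteq I$, so
$y_2$ is $w$-orthogonal to $Y_I$ by \eqref{E:Local}. Hence
$(1-S_I)y=y_2$ and $H_{JI}y=0$.

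(b) By (a), and since $S_K(1-S_I)=0$,
\[
H_{JK}H_{KI}=H_{JK}\Pi_K(1-S_I)=\Pi_J(1-S_K)(1-S_I)=H_{JI}.
\]

(c) By \eqref{E:Local}, the sum equals
$\langle S_Iy,(1-S_I)z\rangle_w=0$.
\end{proof}

\subsection{A maximal inequality}

For a general weight, the operators $H_{JI}$ may have very large norms.
The next lemma shows that this happens only on a set of small weight.

\begin{lemma}\label{L:Max}
For a weight $w$, put $h_J=\max_{I\supseteq J}\|H_{JI}\|$. Then
\[
\sum_Jw_Jh_J^2\le15\,t^6.
\]
\end{lemma}

We shall use the following inequality: every real polynomial $p$ of
degree less than $t$ satisfies
\begin{equation}\label{E:Poly}
p(0)^2\le2t^4\int_0^1u\,p(u)^2\,du.
\end{equation}
To see this, expand $p$ in the Jacobi polynomials
$p_j(u)=P_j^{(0,1)}(2u-1)$. They are orthogonal for the measure $u\,du$
on $[0,1]$, with $\int_0^1u\,p_j^2\,du=1/(2j+2)$ and $|p_j(0)|=j+1$,
see \cite[Chapter IV]{Sze75}. The Cauchy--Schwarz inequality gives
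\eqref{E:Poly} with the constant $2\sum_{j=1}^tj^3\le2t^4$.

\begin{proof}[Proof of Lemma \ref{L:Max}]
For each $J$, choose $\tau(J)\supseteq J$ such that
$h_J=\|H_{J,\tau(J)}\|$, and put
\[
q_I(z)=\sum_{J:\,\tau(J)=I}w_J|H_{JI}z|^2.
\]
We claim that
\begin{equation}\label{E:Carleson}
\sum_Jw_J|H_{J,\tau(J)}y|^2=\sum_Iq_I(\Pi_Iy)\le15\,t^5\|y\|_w^2
\qquad(y\in X).
\end{equation}
The equality holds by Lemma \ref{L:H}(a). The lemma follows by summing
\eqref{E:Carleson} over a $\langle\cdot,\cdot\rangle$-orthonormal basis
of $X$. Indeed, the Hilbert--Schmidt norm dominates the operator norm,
and the sum of $\|y\|_w^2$ over the basis is $\sum_Jw_J\dim B_J\le t$.

\medskip\noindent{\bf Step 1: a perturbed inequality.}
Fix $y\in X$ and $s\ge0$. For $z\in B_I$ put
\[
\Phi_I(z)=\sum_{J\subseteq I}w_J\Big(2\langle\Pi_Jy,H_{JI}z\rangle
-\big(1+s\1_{\{\tau(J)\subseteq I\}}\big)|H_{JI}z|^2\Big).
\]
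This quadratic function is strictly concave on $B_I$, because of the
term $J=I$. Let $z_I(s)$ be its maximizer and $\Psi_I$ its maximum.
Note that $\Psi_I\ge\Phi_I(0)=0$.

If $J$ is contained in a child $K$ of $I$, then $\tau(J)\subseteq I$
exactly when $\tau(J)\subseteq K$ or $\tau(J)=I$. So Lemma \ref{L:H}(b)
gives
\[
\Phi_I(z)+s\,q_I(z)=w_I\big(2\langle\Pi_Iy,z\rangle-|z|^2\big)
+\sum_{K\ \mathrm{child\ of}\ I}\Phi_K(H_{KI}z).
\]
Taking $z=z_I(s)$, we obtain
\[
\Psi_I+s\,q_I(z_I(s))\le w_I|\Pi_Iy|^2
+\sum_{K\ \mathrm{child\ of}\ I}\Psi_K.
\]
We sum over $I$. All the terms $\Psi_I$ cancel except $\Psi_E\ge0$, and
so
\begin{equation}\label{E:Perturbed}
s\sum_Iq_I(z_I(s))\le\|y\|_w^2.
\end{equation}

\medskip\noindent{\bf Step 2: extrapolation to $s=0$.}
Fix $I$ and consider the following operators on $B_I$:
\[
A=\sum_{J\subseteq I}w_JH_{JI}^*H_{JI},\qquad
N=\sum_{J:\,\tau(J)\subseteq I}w_JH_{JI}^*H_{JI}.
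\]
Here $A$ is positive definite and $0\le N\le A$. By Lemma
\ref{L:H}(a) and (c),
\[
\Phi_I(z)=2\langle A\Pi_Iy,z\rangle-\langle(A+sN)z,z\rangle.
\]
Hence $z_I(s)=(1+sA^{-1}N)^{-1}\Pi_Iy$. By Cramer's rule,
\[
p_I(s)=\det(1+sA^{-1}N)\,z_I(s)
\]
is a $B_I$-valued polynomial of degree less than $t$, and
$p_I(0)=\Pi_Iy$. The eigenvalues of $A^{-1}N$ lie in $[0,1]$, so for
$0\le s\le1/t$ the determinant lies between $1$ and
$(1+1/t)^t\le\mathrm{e}$.

Write $q_I$ as a sum of squares of linear forms, and apply
\eqref{E:Poly} to each of these forms evaluated at $p_I(u/t)$. We get
\[
q_I(\Pi_Iy)\le2\mathrm{e}^2t^4\int_0^1u\,q_I\big(z_I(u/t)\big)\,du.
\]
By \eqref{E:Perturbed}, the sum over $I$ of the integrands is at most
$t\|y\|_w^2$. Since $2\mathrm{e}^2<15$, this proves \eqref{E:Carleson}.
\end{proof}

\subsection{Change of density}

For a weight $w$, put $m_I=\E\|\Delta_I\xi\|_w^2$. By orthogonality and
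\eqref{E:Moments},
\begin{equation}\label{E:SumM}
\sum_Im_I=\E\|\xi\|_w^2\le t.
\end{equation}

\begin{lemma}\label{L:Weight}
For every weight $v$ there is a weight $w$ such that, for all $I\in\D$,
\[
w_I\ge\frac{v_I}2,\qquad h_I\le8t^3,\qquad m_I\le4t\,w_I.
\]
Here $h_I$ and $m_I$ are computed with respect to $w$.
\end{lemma}

\begin{proof}
The set $\mathcal W$ of weights satisfying $w\ge v/2$ is compact and
convex. The spaces $Y_I$ do not depend on $w$, so the projections
$S_I$, and hence the numbers $h_I$ and $m_I$, are continuous functions
of $w\in\mathcal W$. Put
\[
\varphi_I(w)=\frac{h_I^2}{60t^6}+\frac{m_I}{4t\,w_I},\qquad
\sigma(w)=\sum_Iw_I\varphi_I(w).
\]
By Lemma \ref{L:Max} and \eqref{E:SumM},
$\sigma(w)\le\frac14+\frac14=\frac12$. Therefore
\[
w\mapsto\Big(w_I\varphi_I(w)+\big(1-\sigma(w)\big)v_I\Big)_{I\in\D}
\]
is a continuous map of $\mathcal W$ into itself. By Brouwer's theorem
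it has a fixed point $w$. At this point
$w_I(1-\varphi_I(w))=(1-\sigma(w))v_I>0$. Thus $\varphi_I(w)<1$ for
every $I$, which gives the two remaining estimates.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{T:Trunc}]
Fix $\lambda>0$ and a weight $v$. Let $w$ be given by Lemma
\ref{L:Weight}, and put $C=8t^3$.

\medskip\noindent{\bf Construction of $g$.}
We add up the differences $\Delta_I\xi$ from the root downwards,
omitting those which would violate the bound $\lambda$. Precisely, we
define random variables $\theta_I\in\{0,1\}$ recursively. If $\theta_K$
is known for all $K\supsetneq I$, put
\[
g_I=\sum_{K\supsetneq I}\theta_K\Delta_K\xi,
\]
and let $\theta_I=1$ if and only if
\[
|\Pi_J(g_I+\Delta_I\xi)|\le\lambda\quad\hbox{for all }J\subsetneq I.
\]
Finally, set
\[
g=\sum_I\theta_I\Delta_I\xi,\qquad
r=\xi-g=\sum_I(1-\theta_I)\Delta_I\xi.
\]

We have $g_E=0$, and $g_K=g_I+\theta_I\Delta_I\xi$ if $K$ is a child of
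$I$. By induction, $|\Pi_Jg_I|\le\lambda$ whenever $J\subseteq I$. By
\eqref{E:Local}, $\Pi_Ig=\Pi_Ig_I$. Hence, for every choice of signs,
\begin{equation}\label{E:Bounded}
|\Pi_Ig|\le\lambda\qquad(I\in\D).
\end{equation}

\medskip\noindent{\bf Omissions are rare.}
Suppose that $\theta_I=0$. Then there are a child $K$ of $I$ and a set
$J\subseteq K$ such that $|\Pi_J(g_I+\Delta_I\xi)|>\lambda$. Since
\[
g_I+\Delta_I\xi=\sum_{L\supsetneq K}\Delta_L\xi
-\sum_{L\supsetneq I}\Delta_Lr,
\]
formula \eqref{E:H}, Lemma \ref{L:H}(a), and the bound $h_J\le C$ give
\[
\lambda<|H_{JK}\xi-H_{JI}r|\le C\big(|\Pi_K\xi|+|\Pi_Ir|\big).
\]
Thus, denoting the children of $I$ by $I'$ and $I''$, we have
\[
\lambda^2<2C^2\big(|\Pi_{I'}\xi|^2+|\Pi_{I''}\xi|^2+|\Pi_Ir|^2\big).
\]
By Markov's inequality and \eqref{E:Moments},
\[
\PP(\theta_I=0)\le\frac{2C^2}{\lambda^2}\big(2t+\E|\Pi_Ir|^2\big).
\]
We multiply by $m_I$ and sum, using \eqref{E:SumM} and
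$m_I\le4t\,w_I$. By orthogonality,
$\E\|r\|_w^2\le\E\|\xi\|_w^2\le t$. Hence
\begin{equation}\label{E:Rare}
\sum_Im_I\PP(\theta_I=0)
\le\frac{2C^2}{\lambda^2}\big(2t^2+4t\,\E\|r\|_w^2\big)
\le\frac{12C^2t^2}{\lambda^2}.
\end{equation}

\medskip\noindent{\bf The error is small on average.}
By orthogonality, the second inequality in \eqref{E:Moments}, and two
applications of the Cauchy--Schwarz inequality,
\begin{align*}
\E\|r\|_w^2
&=\sum_I\E\big[\1_{\{\theta_I=0\}}\|\Delta_I\xi\|_w^2\big]
\le\sqrt3\sum_Im_I\,\PP(\theta_I=0)^{1/2}\\
&\le\sqrt3\Big(\sum_Im_I\Big)^{1/2}
\Big(\sum_Im_I\PP(\theta_I=0)\Big)^{1/2}
\le\frac{6Ct^{3/2}}{\lambda}.
\end{align*}
The last step uses \eqref{E:SumM} and \eqref{E:Rare}. Since $v\le2w$,
we conclude that
\begin{equation}\label{E:Average}
\sum_Iv_I\,\E|\Pi_I(\xi-g)|^2\le\frac{12Ct^{3/2}}\lambda
=\frac{\Lambda_t}{\lambda}.
\end{equation}

\medskip\noindent{\bf Removing the weight.}
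The functions $g:\{-1,1\}^k\to X$ satisfying \eqref{E:Bounded} form a
compact convex set, which does not depend on $v$. The left-hand side of
\eqref{E:Average} is continuous, convex in $g$, and linear in $v$. We
have shown that its minimum over $g$ is at most $\Lambda_t/\lambda$ for
every strictly positive probability vector $v$. By continuity this
holds for every probability vector. The minimax theorem now gives one
function $g$ which satisfies \eqref{E:Bounded}, and \eqref{E:Average}
for all $v$ at once. This is \eqref{E:Goal}.
\end{proof}

\section{Consequences for graphs, fractals, and martingales}
\label{S:Cons}

\subsection{Recursive and minor-closed families}

Let $B$ be a finite connected directed graph with two distinguished
vertices. The \emph{recursive family} $(B_n)$ generated by $B$ starts
with a single edge $B_0$, and $B_n$ is obtained by substituting a copy
of $B$ for every edge of $B_{n-1}$; see \cite{DKO20}. Diamond graphs
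and Laakso graphs are of this form.

\begin{corollary}\label{C:Families}
Let $\mathcal G$ be a recursive family, or the class of connected
graphs in a minor-closed family which omits some planar graph. Give the
graphs in $\mathcal G$ arbitrary edge lengths. Then the spaces
$\lf(G)$, $G\in\mathcal G$, have cotype $2$ and satisfy Grothendieck's
theorem, with constants depending only on $\mathcal G$. Moreover:
\begin{enumerate}
\item[{\rm(a)}] every linear embedding of $\ell_\infty^k$ into one of
these spaces has distortion at least $c_{\mathcal G}\sqrt k$, where
$c_{\mathcal G}>0$;
\item[{\rm(b)}] for every $K<\infty$ there is a finite metric space
which does not embed with distortion $K$ into the earth mover distance
over any of these graphs.
\end{enumerate}
\end{corollary}

\begin{proof}
For $B_n$, take as bags the vertex sets of all copies of $B$ created
during the construction, and join each copy to the copy containing the
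edge which it replaces. This shows that the treewidth is at most
$|V(B)|-1$. In the minor-closed case, the treewidth is bounded by the
theorem of Robertson and Seymour \cite{RS86}. So Theorem \ref{T:Graph}
applies.

Part (a) follows from $C_2(\ell_\infty^k)\ge\sqrt k$. For (b), note that
the $\ell_2$-sum of all the spaces in question has cotype $2$. It is a
known consequence of Ribe's theorem that a Banach space of finite
cotype does not contain all finite metric spaces with uniformly bounded
distortion; see \cite{ANN18}.
\end{proof}

\subsection{Grothendieck's inequality for Lipschitz functions}

For an edge $e=pq$, write $\nabla f(e)=(f(p)-f(q))/\ell(e)$.

\begin{corollary}
For every $t$ there is $K_t<\infty$ with the following property. If
$G=(V,E)$ is a weighted graph of treewidth at most $t$, and $\beta$ is
a bilinear form of norm at most $1$ on $\lip_0(G)$, then there are
probability measures $\mu$ and $\nu$ on $E$ such that
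\[
|\beta(f,h)|\le K_t\,\|\nabla f\|_{L_2(\mu)}\|\nabla h\|_{L_2(\nu)}
\qquad(f,h\in\lip_0(G)).
\]
\end{corollary}

\begin{proof}
Let $X=\lf(G)$, and regard $\beta$ as an operator $T:X^*\to X$. By
Theorem \ref{T:General}(i) and (ii), $\pi_2(T)\le(8\Lambda_t)^4$. Apply
Pietsch's factorization theorem to the isometric embedding
$\nabla:X^*\to\ell_\infty(E)$. It gives $T=T_1\nabla$, where $T_1$ is
defined on a subspace $\mathcal H$ of some $L_2(\mu)$ and
$\|T_1\|\le(8\Lambda_t)^4$. By (ii) again, $T_1^*:X^*\to\mathcal H$
satisfies $\pi_2(T_1^*)\le(8\Lambda_t)^5$. A second application of
Pietsch's theorem gives $\nu$, with $K_t=(8\Lambda_t)^5$.
\end{proof}

\subsection{Infinite metric spaces}

\begin{corollary}\label{C:Infinite}
Suppose that a metric space $M$ has an increasing sequence of finite
subsets $V_n$ with dense union, and that each $V_n$ is isometric to a
weighted graph of treewidth at most $t$. Then $\lf(M)$ has cotype $2$
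and satisfies Grothendieck's theorem.
\end{corollary}

\begin{proof}
The spaces $\lf(V_n)$ are increasing subspaces of $\lf(M)$ with dense
union. Each of the two properties is an inequality for finite sequences
of vectors, so it is enough to check it for sequences in one of the
spaces $\lf(V_n)$. There it holds by Theorem \ref{T:Graph}.
\end{proof}

\begin{remark}
The corollary applies to the limits of the rescaled diamond graphs and
Laakso graphs. Their free spaces do not embed into $L_1$
\cite{BGS23,GO26}. It also applies to the Sierpi\'nski gasket with its
geodesic metric: for the approximating graphs, take as bags the three
corners and three side midpoints of each triangle which is subdivided.
\end{remark}

\subsection{Quotients of $L_1$ by martingale subspaces}

Let $(\Sigma_n)_{n\ge0}$ be an increasing sequence of finite
$\sigma$-algebras which generates the $\sigma$-algebra of a probability
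space $\Omega$. Suppose that $\Sigma_0$ is trivial and that each atom
$A$ of $\Sigma_n$ is the union of at most $m$ atoms of $\Sigma_{n+1}$,
its \emph{successors}. For each such pair $(n,A)$, let $W_{n,A}$ be an
arbitrary linear space of $\R^d$-valued, $\Sigma_{n+1}$-measurable
functions which are supported on $A$ and have mean zero. Let $Z$ be the
closed span of all the $W_{n,A}$ in $L_1(\Omega;\ell_1^d)$.

\begin{corollary}\label{C:Martingale}
The space $X=L_1(\Omega;\ell_1^d)/Z$ satisfies
$C_2(X)\le8\Lambda_{md}$ and $\gt(X)\le32\Lambda_{md}$.
\end{corollary}

\begin{proof}
Let $Z_n$ be the span of the spaces $W_{j,A}$ with $j<n$. Conditional
expectation with respect to $\Sigma_n$ maps $Z$ onto $Z_n$. Hence the
spaces $X^{(n)}=L_1(\Sigma_n;\ell_1^d)/Z_n$ embed isometrically into
$X$, and they increase and have dense union. As in Corollary
\ref{C:Infinite}, it suffices to consider $X^{(n)}$.

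Its unit ball is the absolutely convex hull of the classes of the
functions $\1_Ae_i/\PP(A)$, where $A$ is an atom of $\Sigma_n$ and
$e_i$ is a coordinate vector. Decompose this system along the
filtration, splitting off successors one at a time, and at the last
level split off the coordinates one at a time. The sets arising at the
last level have at most $d$ elements. Any other set $I$ corresponds to
a union $U$ of successors of one atom $A$.

An element of $B_I$ is the class of $z\1_U$ for some $z\in Z_n$. Expand
$z$ in the spaces $W_{j,A'}$. Each term is supported in $U$, or
vanishes on $U$, or is constant on each successor of $A$. Thus, modulo
$Z_n$, the function $z\1_U$ is supported on $U$ and constant on each
successor of $A$. So $\dim B_I\le md$, and Theorem \ref{T:General}
applies.
\end{proof}

The same proof works if a space of constant functions is added to $Z$.
With the dyadic filtration and $d=1$, we obtain all quotients of $L_1$
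by closed spans of subsequences of the Haar system. In this case the
assertion about cotype is the theorem of \cite{DKOS26}.

\subsection{Open problems}

We have not tried to optimize the exponent $9/2$. For general systems
of vectors it cannot be less than $1/2$, but for graphs we do not know
whether a power of $t$ is needed.

\begin{problem}
What is the order of growth of the largest cotype $2$ constant of
$\lf(G)$ over weighted graphs $G$ of treewidth $t$?
\end{problem}

\begin{problem}
Does Corollary \ref{C:Families} hold for every proper minor-closed
family of graphs?
\end{problem}

\end{document}
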